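# Mixing times of polynomial Chung–Diaconis–Graham processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the chain $X_{n+1}=f(X_n)+\varepsilon_{n+1}$ on $\mathbb F_p$, where $f$ is a non-linear permutation polynomial of bounded degree. The best known bound on its mixing time was $p^{1+o(1)}$. We prove the bound $\exp(O(\sqrt{\log p}))$ for every such $f$, and for the square-and-add chain when $p\equiv3\pmod 4$. For $f=ax^d+c$ we determine the order of the mixing time: it is $\log p$ for all but $p^{1/2+\delta}$ values of $c$. This settles the problem for almost all cubic permutation polynomials.

## 1. Introduction

Let $p$ be a prime, and let $\varepsilon_1,\varepsilon_2,\dots$ be independent with law $\mu$ on $\mathbb F_p$. Consider the Markov chain

$$X_{n+1}=f(X_n)+\varepsilon_{n+1}.\tag{1}$$

Call $\mu$ *$\alpha$-nondegenerate* if two distinct points each have mass at least $\alpha$. The mixing time $t_{\rm mix}$ is the least $n$ such that, from every starting point, $X_n$ is within $1/4$ of stationarity in total variation. If $f$ is a bijection and $\mu$ is supported on boundedly many points, counting reachable states gives $t_{\rm mix}\gg\log p$.

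### Previous results

The case of linear $f$ is the process of Chung, Diaconis and Graham [CDG]. Chatterjee and Diaconis [CD] showed that a uniformly random bijection $f$ gives $t_{\rm mix}=O(\log p)$, and asked for explicit examples. He, Pham and Xu [HPX] proved $t_{\rm mix}\asymp\log p$ for $f(x)=1/x$, using the Bourgain–Gamburd theorem [BG] for $\mathrm{SL}_2(\mathbb F_p)$.

Much less was known for polynomials of degree at least two.

* He [He] proved $t_{\rm mix}\le p^{1+o(1)}$ for non-linear rational bijections of bounded degree, such as $x^3$ when $p\equiv2\pmod3$. He raised the problem of finding the true order.
* Diaconis, He and Isaacs [DHI] asked for the rate of convergence of the square-and-add chain $X_{n+1}=X_n^2\pm1$. For $p\equiv3\pmod4$, He proved the bound $p^{1+o(1)}$ for its lazy version, and Shkredov [Sh] improved this to $O(p\log p)$.
* Shkredov suggested that the right answer for (1) is $O(\log p)$. He obtained $\exp(O(\log p/\log\log p))$ for some related, non-polynomial chains.

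To my knowledge, no bound $p^{1-c}$ was known for non-linear polynomials of bounded degree.

### New results

Throughout, $C$ denotes an absolute constant that may change from line to line. Let $\ell^2_0$ be the space of functions on $\mathbb F_p$ with sum zero, and let $\|\cdot\|_0$ be the operator norm on it.

**Theorem 1.** (a) Let $f\in\mathbb F_p[x]$ permute $\mathbb F_p$ and have degree $d$, with $2\le d<p$. If $\mu$ is $\alpha$-nondegenerate, the chain (1) satisfies
$$t_{\rm mix}\le\alpha^{-2}\exp\big(C\sqrt{\log d\,\log p}\big).$$
(b) If $p\equiv3\pmod4$ and $\gamma\ne0$, the chain $X_{n+1}=X_n^2\pm\gamma$ with fair independent signs satisfies $t_{\rm mix}\le\exp(C\sqrt{\log p})$.

Thus, for fixed $\alpha$, the mixing time is $p^{o(1)}$ whenever $d=p^{o(1)}$.

**Theorem 2.** For $d\ge3$ and $\delta>0$ there are $\kappa>0$ and $p_0$ with the following property. Let $p\ge p_0$ with $\gcd(d,p-1)=1$, let $a\in\mathbb F_p^\times$, and let $\mu$ be $\alpha$-nondegenerate. Then for all but at most $p^{1/2+\delta}$ values $c\in\mathbb F_p$, the transition matrix $K$ of
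$$X_{n+1}=aX_n^d+c+\varepsilon_{n+1}$$
satisfies $\|K^3\|_0^2\le1-\kappa\alpha$. In particular, $t_{\rm mix}=O_{d,\delta}(\alpha^{-1}\log p)$.

For $p>3$, every cubic permutation polynomial has the form $a(x+b)^3+c$ [LN, Chapter 7], and a translation of the state space removes $b$. So with steps uniform on $\{0,\pm1\}$ or on $\{\pm1\}$, all but a proportion $O(p^{-1/2+\delta})$ of cubic permutation polynomials have $t_{\rm mix}\asymp\log p$.

The proof of Theorem 1 also gives an isoperimetric inequality that does not require $f$ to be injective.

**Theorem 3.** Let $f\in\mathbb F_p[x]$ have degree $d$, with $2\le d<p$. Every nonempty $A\subset\mathbb F_p$ with $|A|\le p/2$ satisfies
$$|(A+1)\setminus A|+|f(A)\setminus A|\ge d^{-C}\,|A|\exp\big(-C\sqrt{\log d\,\log|A|}\big).$$

We do not prove $t_{\rm mix}=O(\log p)$ for a prescribed polynomial such as $x^3$. For that chain our bound is the one in Theorem 1.

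### Method

We follow the strategy of [HPX]. Symmetrizing a power of the chain, as in [CD], shows that slow mixing produces something almost invariant under a translation and under its conjugates by $f$. The algebraic structure of words in these maps then rules this out. In [HPX] the words lie in $\mathrm{SL}_2$. Here their degrees grow exponentially, so the Bourgain–Gamburd theorem must be replaced.

For Theorems 1 and 3 we build a determinant from the words and show that an almost invariant set gives it too many zeros. The mechanism that turns coincidences of values into high-order vanishing is adapted from Lewko's proof [Le] of the Szemerédi–Trotter theorem in arbitrary fields (see also [MX]). The new ingredient is a zero estimate for long words, Lemma 5. Its Wronskian step is of a classical type; compare [GK].

For Theorem 2 we count large eigenvalues by a trace argument, as in [SX, BG]. The high multiplicity of eigenvalues used there is unavailable. We show instead that the corresponding eigenfunctions have small Fourier coefficients, and then average over $c$.

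We use throughout the standard bound, valid for doubly stochastic $K$ and the uniform measure $\pi$:

$$\|K^n(x,\cdot)-\pi\|_{TV}\le\tfrac12\sqrt p\;\|K^m\|_0^{\lfloor n/m\rfloor}.\tag{2}$$

## 2. A zero estimate for words

Write $[L]=\{0,\dots,L-1\}$. When $L\le p$ we view it as a subset of $\mathbb F_p$.

**Lemma 4.** Let $H\in\mathbb F_p[T,Z]$ be nonzero, with $\deg_TH<\ell$ and $e=\deg_ZH<p$. Suppose that $\ell\le L\le p$, that $s\ge\ell$, and that $(Z-b)^s$ divides $H(b,Z)$ for every $b\in[L]$. Then $\ell e\ge(L-\ell)(s-\ell)$.

*Proof.* Let $V\subset\mathbb F_p[Z]$ be the span of the coefficients of $H$ as a polynomial in $T$. Put $m=\dim V\le\ell$. Choose a monic basis of $V$ with distinct degrees $e_1,\dots,e_m<p$, and let $W$ be its Wronskian. The coefficient of $Z^{\sum e_i-\binom m2}$ in $W$ is $\prod_{i<j}(e_j-e_i)\neq0$. So $W\ne0$, and $\deg W\le\ell e$.

The polynomial $H(b,Z)$ is nonzero for at least $L-\ell$ values $b\in[L]$. For each such $b$, it belongs to some basis of $V$. A change of basis multiplies $W$ by a nonzero constant, so $W$ vanishes at $b$ to order at least $s-m+1\ge s-\ell$. Counting zeros of $W$ proves the lemma. ∎

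Fix $f\in\mathbb F_p[x]$ of degree $d$, with $2\le d<p$, and fix $k\ge1$. For $t=(t_0,\dots,t_k)\in\Omega:=[L]^{k+1}$, define polynomials in $x$ by

$$u_0=x+t_0,\qquad u_j=f(u_{j-1})+t_j\quad(1\le j\le k),\qquad w_t=u_k.$$

**Lemma 5.** Let $q,\ell\ge1$ be integers with $L=(2q+1)\ell\le p$. Let $F\in\mathbb F_p(x)[T_0,\dots,T_{k-1},Y]$ be nonzero, of degree less than $\ell$ in each $T_i$ and less than $p$ in $Y$. If
$$F(t_0,\dots,t_{k-1},w_t)=0\quad\text{for all }t\in\Omega,$$
then $\deg_YF\ge q^kL$.

*Proof.* Give $\mathbb K=\mathbb F_p(x)$ the non-archimedean absolute value $|g|=\exp(\deg g)$. Let $\mathcal O$ be its valuation ring, whose residue field is $\mathbb F_p$. We show that the points $w_t$ form a tree of nested clusters in $\mathbb K$, and we apply Lemma 4 at each level of the tree.

**The clusters.** The leading term of $u_i$ has degree $d^i$ and does not depend on $t$. Suppose $t$ and $t'$ first differ in coordinate $j$, and let $u_i'$ be the polynomials attached to $t'$. Then $u_j-u_j'=t_j-t_j'\ne0$. For $j\le i<k$,
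$$u_{i+1}-u_{i+1}'=(u_i-u_i')\,\frac{f(u_i)-f(u_i')}{u_i-u_i'}+(t_{i+1}-t_{i+1}').$$
Since $p\nmid d$, the quotient has degree $(d-1)d^i>0$, and its leading term does not depend on $t,t'$. Consequently there are nonzero monomials $r_j$ of degree $d^k-d^j$, independent of $t,t'$, such that

$$w_t-w_{t'}=(t_j-t_j')\,r_j+\text{terms of lower degree}.\tag{3}$$

Note that $|r_0|>|r_1|>\dots>|r_k|$.

For a prefix $\tau\in[L]^j$, where $0\le j\le k$, put $y_\tau=w_{(\tau,0,\dots,0)}$. By (3), whenever $t$ extends $\tau$,

$$(w_t-y_\tau)/r_j\ \text{ lies in }\mathcal O\text{ and has residue }t_j.\tag{4}$$

**The induction.** The norm of a polynomial over $\mathbb K$ is the largest absolute value of its coefficients. Given nonzero $G\in\mathbb K[T_j,\dots,T_{k-1},Z]$, scale it to have norm one and let $\overline G$ be its reduction over $\mathbb F_p$. Put $\deg^*G=\deg_Z\overline G$. This does not depend on the scaling, and it is at most $\deg_ZG$.

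We prove the following by downward induction on $j$. The case $j=0$ gives the lemma.

> Let $\tau\in[L]^j$. Let $F\in\mathbb K[T_j,\dots,T_{k-1},Y]$ be nonzero and obey the degree bounds of the lemma. Suppose $F(t_j,\dots,t_{k-1},w_t)=0$ for every $t$ extending $\tau$. Then $G=F(T_j,\dots,T_{k-1},y_\tau+r_jZ)$ satisfies $\deg^*G\ge q^{k-j}L$.

Scale $F$ so that $G$ has norm one. If $j=k$, then $\overline G$ is a nonzero polynomial in $Z$ alone. By (4) it vanishes on $[L]$, so its degree is at least $L$.

Now let $j<k$. Put $s=q^{k-j-1}L$ and $T'=(T_{j+1},\dots,T_{k-1})$. We claim that

$$(Z-b)^s\ \text{ divides }\ \overline G(b,T',Z)\quad\text{for every }b\in[L].\tag{5}$$

We may assume $\overline G(b,T',Z)\ne0$. Let $(Z-b)^m$ be the exact power of $Z-b$ dividing it. Put $\beta=(y_{(\tau,b)}-y_\tau)/r_j$ and $\rho=r_{j+1}/r_j$. Then $\beta\in\mathcal O$ has residue $b$, and $|\rho|<1$. Write
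$$G(b,T',\beta+Z)=\sum_i g_i(T')Z^i.$$
Every $g_i$ has norm at most one, and $g_m$ has norm one. We have
$$F(b,T',y_{(\tau,b)}+r_{j+1}Z)=\sum_i\rho^ig_i(T')Z^i.$$
The terms with $i>m$ have smaller norm than the term $i=m$, so this polynomial has $\deg^*\le m$. The inductive hypothesis, applied to the nonzero polynomial $F(b,T',Y)$ and the prefix $(\tau,b)$, gives $\deg^*\ge s$. Hence $m\ge s$, proving (5).

Choose a monomial in $T'$ whose coefficient $H(T_j,Z)$ in $\overline G$ is nonzero. By (5), Lemma 4 applies to $H$. Since $s\ge L\ge2\ell$,
$$\deg^*G\ge\deg_ZH\ge\frac{L-\ell}{\ell}(s-\ell)\ge2q\cdot\frac s2=q^{k-j}L.\qquad∎$$

## 3. Almost invariant sets

The next proposition allows the set to change at each step. This is what lets us treat chains that are neither lazy nor reversible.

**Proposition 6.** Let $f\in\mathbb F_p[x]$ have degree $d$, with $2\le d<p$. Let $k\ge1$ and $1\le N\le p/2$ be integers. Let $A_0,\dots,A_k\subset\mathbb F_p$ satisfy $|A_0|\ge N/2$, $|A_k|\le4N/3$, and
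$$\#\{y\in A_j:y+1\notin A_j\}\le\eta N\qquad(0\le j\le k),$$
$$\#\{y\in A_{j-1}:f(y)\notin A_j\}\le\eta N\qquad(1\le j\le k).$$
Then $\eta\ge d^{-Ck}N^{-2/k}$.

*Proof.* Set
$$D=2N,\qquad h=32d^k,\qquad\ell=10khd^k,\qquad q=\lceil D^{1/k}\rceil,\qquad L=(2q+1)\ell.$$
Then $L\le6D^{1/k}\ell\le d^{Ck}N^{1/k}$.

If $\eta N<1$, all the counts in the hypothesis vanish. Then successively $A_0=A_1=\dots=A_k=\mathbb F_p$, which contradicts $|A_k|\le2p/3$. So $\eta\ge1/N$. If $L>p$, this gives $\eta>1/L$ and we are done. Assume from now on that $L\le p$.

**Step 1: few words leave the sets.** For $a\in A_0$ let
$$B_a=\{t\in\Omega:w_t(a)\notin A_k\}.$$
Fix $t$, and compare the sequence
$$a,\ u_0(a),\ f(u_0(a)),\ u_1(a),\ \dots,\ f(u_{k-1}(a)),\ u_k(a)$$
with the sets $A_0,A_0,A_1,A_1,\dots,A_k,A_k$. If $t\in B_a$, some term lies in its set while the next does not. At a translation step there are at most $(L-1)\eta N$ possible values for that term. At an application of $f$ there are at most $\eta N$. Each term is a nonconstant polynomial in $a$ of degree at most $d^k$, so it takes each value at most $d^k$ times. Summing over the steps and over $t$ gives

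$$\sum_{a\in A_0}|B_a|\le(k+1)Ld^k\,\eta N\,|\Omega|.\tag{6}$$

**Step 2: a nonzero determinant.** For $\mathbf i=(i_0,\dots,i_{k-1})$ write $t^{\mathbf i}=t_0^{i_0}\cdots t_{k-1}^{i_{k-1}}$. Consider the matrix over $\mathbb F_p[x]$ with rows indexed by $t\in\Omega$, columns indexed by $(\mathbf i,j)\in[\ell]^k\times[D]$, and entries
$$t^{\mathbf i}\,w_t(x)^j.$$
It has $n=\ell^kD$ columns. Since $D\le p$ and $D\le q^k$, Lemma 5 shows that they are linearly independent over $\mathbb F_p(x)$. Fix a nonzero $n\times n$ minor $\Delta(x)$. Then

$$\deg\Delta\le nDd^k=hNn/16.\tag{7}$$

**Step 3: its order of vanishing.** Fix $a\in A_0$. Let $V_a\subset\mathbb F_p^{\Omega}$ be spanned by the indicator functions of the points of $B_a$, together with the functions
$$t\mapsto t^{\mathbf i}\,\mathbf 1[w_t(a)=b]\qquad\big(b\in A_k,\ \mathbf i\in[\ell+hd^k]^k\big).$$
By the choice of $\ell$,
$$\dim V_a\le\frac{4N}3\,\ell^k\Big(1+\frac1{10k}\Big)^k+|B_a|\le\frac34n+|B_a|.$$

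The difference $v_t(z)=w_t(a+z)-w_t(a)$ does not involve $t_k$. It is a polynomial in $z,t_0,\dots,t_{k-1}$ that is divisible by $z$ and has degree at most $d^k$ in each $t_i$. Moreover,
$$t^{\mathbf i}w_t(a+z)^j\equiv\sum_{r\le\min(j,h-1)}\binom jr\,w_t(a)^{j-r}\,t^{\mathbf i}v_t(z)^r\pmod{z^h}.$$
So in every column, the coefficients of $z^0,\dots,z^{h-1}$ lie in $V_a$ as functions of $t$.

Restrict to the $n$ rows of the chosen minor. At least $n/4-|B_a|$ independent linear functionals on $\mathbb F_p^n$ annihilate the restriction of $V_a$. After invertible row operations over $\mathbb F_p$, that many rows are therefore divisible by $z^h$. Hence
$$\operatorname{ord}_{x=a}\Delta\ge h\,(n/4-|B_a|).$$

**Step 4: counting zeros.** Sum the last inequality over $a\in A_0$ and compare with (7). Since $|A_0|\ge N/2$, we get $\sum_a|B_a|\ge Nn/16$. Also
$$|\Omega|=L^{k+1}\le L\,(6D^{1/k}\ell)^k=6^kLn.$$
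Now (6) gives
$$\eta^{-1}\le16(k+1)(6d)^kL^2\le d^{Ck}N^{2/k}.\qquad∎$$

*Proof of Theorem 3.* We have $\#\{y\in A:f(y)\notin A\}\le d\,|f(A)\setminus A|$. Apply Proposition 6 with every $A_j=A$, with $N=|A|$, and with $k=1+\lfloor\sqrt{\log N/\log d}\rfloor$. ∎

## 4. Proof of Theorem 1

**Proposition 7.** Let $K$ be a doubly stochastic matrix on $\mathbb F_p$. Suppose there are a polynomial $f$ of degree $d$ with $2\le d<p$, an element $\gamma\ne0$, and $\alpha>0$ such that:

1. $K(x,f(x))\ge\alpha$ for every $x$;
2. for every $y$ there is $x$ with $K(x,y)\ge\alpha$ and $K(x,y+\gamma)\ge\alpha$.

Then $t_{\rm mix}\le\alpha^{-2}\exp(C\sqrt{\log d\,\log p})$.

*Proof.* After rescaling the state space we may take $\gamma=1$. Let $k=\lceil\sqrt{\log p/\log d}\,\rceil$ and
$$R=K^{k+1}(K^{k+1})^{\mathsf T}.$$
This matrix is symmetric and stochastic, and its second eigenvalue is $\|K^{k+1}\|_0^2$. Choose a nonempty set $A$ with $N=|A|\le p/2$ that minimizes
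$$\beta=\frac1N\sum_{x\in A,\ y\notin A}R(x,y).$$
Cheeger's inequality [LP, Theorem 13.10] gives

$$1-\|K^{k+1}\|_0^2\ge\beta^2/2.\tag{8}$$

Consider the row vectors $g_j=\mathbf 1_AK^{j+1}$ for $-1\le j\le k$. Their entries lie in $[0,1]$ and sum to $N$. Their $\ell^2$ norms are nonincreasing, and $\|g_k\|_2^2=(1-\beta)N$. Hence
$$\sum_yg_j(y)(1-g_j(y))\le\beta N\quad\text{for every }j.$$
Put $A_j=\{y:g_j(y)>1/2\}$. Then $\|g_j-\mathbf 1_{A_j}\|_1\le2\beta N$. Since $K$ is doubly stochastic, for $0\le j\le k$ we obtain

$$\sum_{x\in A_{j-1},\,y\notin A_j}K(x,y)+\sum_{x\notin A_{j-1},\,y\in A_j}K(x,y)=\|\mathbf 1_{A_{j-1}}K-\mathbf 1_{A_j}\|_1\le4\beta N.\tag{9}$$

By (9) and the first hypothesis, at most $4\beta N/\alpha$ points $x\in A_{j-1}$ have $f(x)\notin A_j$.

Next suppose $y\in A_j$ and $y+1\notin A_j$. Take $x$ as in the second hypothesis. If $x\in A_{j-1}$, the pair $(x,y+1)$ occurs in the first sum in (9). Otherwise $(x,y)$ occurs in the second. Distinct $y$ give distinct pairs, so there are at most $4\beta N/\alpha$ such $y$.

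If $\beta\le1/6$, then $2N/3\le|A_j|\le4N/3$ for all $j$, and Proposition 6 applies with $\eta=4\beta/\alpha$. So in all cases
$$\beta\ge\min\Big(\frac16,\ \frac\alpha4d^{-Ck}p^{-2/k}\Big)\ge\alpha\exp\big(-C\sqrt{\log d\,\log p}\big).$$
By (2) and (8), $t_{\rm mix}\le C(k+1)\beta^{-2}\log p$. This proves the proposition. ∎

*Proof of Theorem 1.* (a) Let $s$ and $s+\gamma$ be two points of $\mu$-mass at least $\alpha$. Since $f$ is a bijection, Proposition 7 applies with the polynomial $f+s$.

(b) Consider the chain $Y_{n+1}=\pm Y_n^2\pm\gamma$, with two independent fair signs. Because $-1$ is not a square, exactly one of $z,-z$ is a square for each $z\neq0$. Hence this chain is doubly stochastic. It satisfies Proposition 7 with polynomial $x^2-\gamma$, step $2\gamma$ and $\alpha=1/4$.

If $X_0=Y_0$, then $X_n^2$ and $Y_n^2$ have the same law, so $X_{n+1}$ has the law of $Y_n^2\pm\gamma$. Let $U$ be uniform on $\mathbb F_p$. The distance from the law of $X_{n+1}$ to that of $U^2\pm\gamma$ is then at most the distance from the law of $Y_n$ to uniform. Thus the law of $U^2\pm\gamma$ is the unique stationary law, and the bound follows. ∎

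## 5. Proof of Theorem 2

This section is independent of Sections 2–4. Assume $\delta\le1/2$ and that $p$ is large in terms of $d,\delta$. By rescaling the state space and relabelling $a$ and $c$, we may assume $\mu(0),\mu(1)\ge\alpha$.

Define unitary operators on $\ell^2(\mathbb F_p)$ by
$$T_t\phi(x)=\phi(x+t),\qquad\Pi\phi(x)=\phi(ax^d),\qquad U_s=\Pi T_s\Pi^{-1}.$$
Then $K=\Pi T_cP_\mu$, where $P_\mu=\sum_s\mu(s)T_s$. The two conjugate translation groups $\{T_t\}$ and $\{U_s\}$ do not depend on $c$. Let $e_\xi(x)=p^{-1/2}\exp(2\pi i\xi x/p)$ be the Fourier basis.

We use the following case of Bombieri's theorem [Bo, Theorem 6]. Let $\mathcal C$ be an absolutely irreducible affine curve over $\mathbb F_p$ of degree $e<p$. Let $\lambda$ be a linear polynomial over $\mathbb F_p$ that is nonconstant on $\mathcal C$. Then

$$\Big|\sum_{z\in\mathcal C(\mathbb F_p)}\exp(2\pi i\lambda(z)/p)\Big|\le Ce^2\sqrt p.\tag{10}$$

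### 5.1. Words in the two translation groups

The next lemma is a quantitative freeness statement. Related freeness theorems for translations and powers are due to White [W] and Cohen [Co].

**Lemma 8.** Let $W=T_{t_0}U_{s_1}T_{t_1}\cdots U_{s_m}T_{t_m}$, where $m\ge1$ and $d^m<p$. Suppose that $s_1,\dots,s_m$ and $t_1,\dots,t_{m-1}$ are all nonzero. Then
$$\operatorname{Tr}W\le d^m,\qquad|\langle We_\xi,e_\xi\rangle|\le Cd^{2m}p^{-1/2}\quad(\xi\ne0).$$

*Proof.* Put $\sigma_i=s_i/a$. Define $\mathcal C\subset\mathbb A^{m+1}$ by
$$x_i^d=(x_{i-1}+t_{i-1})^d+\sigma_i\qquad(1\le i\le m).$$
Since $\gcd(d,p-1)=1$, each $x_0\in\mathbb F_p$ extends to exactly one point of $\mathcal C(\mathbb F_p)$. For that point, $W\phi(x_0)=\phi(x_m+t_m)$.

We show that $\mathcal C$ is absolutely irreducible. Start with $\mathcal F_0=\overline{\mathbb F}_p(x_0)$, successively adjoin roots to form $\mathcal F_i=\mathcal F_{i-1}(x_i)$, and put $y_i=(x_i+t_i)^d$. We claim that for $0\le i<m$:

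> $(*_i)$ For every $b\in\overline{\mathbb F}_p^{\,\times}$, the function $y_i-b$ has a simple zero at some place of $\mathcal F_i$.

This is clear for $i=0$. If $(*_{i-1})$ holds, then $y_{i-1}+\sigma_i$ has a simple zero. By Eisenstein's criterion, $X^d-y_{i-1}-\sigma_i$ is irreducible over $\mathcal F_{i-1}$. So $\mathcal F_i/\mathcal F_{i-1}$ is cyclic of degree $d$.

Suppose also that $i<m$, and let $b\ne0$. The monic polynomials $(X+t_i)^d-b$ and $X^d-\sigma_i$ are different, because $dt_i\ne0$. The first has $d$ distinct roots, so it has a root $z$ with $z^d\ne\sigma_i$. By $(*_{i-1})$, the function
$$x_i^d-z^d=y_{i-1}-(z^d-\sigma_i)$$
has a simple zero at some place $v$ of $\mathcal F_{i-1}$.

If $z\ne0$, then $v$ splits completely in $\mathcal F_i$, and $x_i-z$ has a simple zero at one of the places above it. If $z=0$, then $v$ is totally ramified, and $x_i$ has a simple zero at the place above it. In both cases, since $z+t_i\ne0$, the function $y_i-b=(x_i+t_i)^d-(z+t_i)^d$ has a simple zero there. This proves $(*_i)$.

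All $m$ extensions therefore have degree $d$. The defining equations are monic, so the coordinate ring of $\mathcal C$ over $\overline{\mathbb F}_p$ embeds in $\mathcal F_m$. Hence $\mathcal C$ is an absolutely irreducible curve. Its degree is at most $d^m$ by Bézout's theorem. Since $x_m\notin\mathcal F_{m-1}$, the linear polynomial $\lambda=x_m+t_m-x_0$ is nonconstant on $\mathcal C$.

The trace of $W$ counts the zeros of $\lambda$ on $\mathcal C(\mathbb F_p)$, so it is at most $d^m$. The second bound is (10) applied to $\xi\lambda$. ∎

**Lemma 9.** Consider a product of $2k+1$ independent random letters, taken alternately from the two factors of the free product $\mathbb F_p*\mathbb F_p$. Suppose each letter takes each value with probability at most $1/L$. Then the reduced product has at most one syllable with probability at most $2^{2k+1}L^{-2k/3}$.

*Proof.* Multiply the letters from left to right. Call a step *bad* if the resulting reduced word does not end in a syllable from the factor just used, and *good* otherwise. Given the past, exactly one value of the new letter makes the step bad.

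A bad step lowers the number of syllables by at most one. A good step never lowers it, and raises it by one unless the previous step was bad. With $b$ bad steps, the final number of syllables is therefore at least $2k+1-3b$. If that number is at most one, then $b\ge2k/3$. A union bound over the set of bad steps finishes the proof. ∎

### 5.2. The large eigenvalues

Put $k=\lfloor\delta\log p/(6\log d)\rfloor$. Fix an integer $L=L(d,\delta)$ such that $2^{2k+1}L^{-2k/3}\le1/p$ for all large $p$. Define
$$P=\frac1L\sum_{t\in[L]}T_t,\qquad Q=\frac1L\sum_{s\in[L]}U_s,\qquad M=P^*Q^*QP.$$
Then $0\le M\le I$, and $M$ preserves $\ell^2_0$.

The power $M^k$ is the expectation of a random product $T_{t_0}U_{s_1}\cdots U_{s_k}T_{t_k}$ to which Lemma 9 applies. Outside an event of probability at most $1/p$, this product reduces to a word as in Lemma 8 with $1\le m\le k$. Hence
$$\operatorname{Tr}M^k\le d^k+1,\qquad\langle M^ke_\xi,e_\xi\rangle\le Cd^{2k}p^{-1/2}\quad(\xi\ne0).$$

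Let $E$ be the orthogonal projection onto the span of the eigenvectors of $M$ in $\ell_0^2$ with eigenvalue at least $1/2$. Then $E\le2^kM^k$ and $Ee_0=0$. Therefore

$$\operatorname{Tr}E\le2^{k+1}d^k,\qquad\max_\xi\langle Ee_\xi,e_\xi\rangle\le C2^kd^{2k}p^{-1/2}.\tag{11}$$

Call $c$ *exceptional* if $\|E\Pi T_cE\|\ge1/2$. The operator $p^{-1}\sum_cT_cET_c^*$ is diagonal in the Fourier basis, with entries $\langle Ee_\xi,e_\xi\rangle$. By (11), the Hilbert–Schmidt norms satisfy
$$\sum_c\|E\Pi T_cE\|_{HS}^2=\operatorname{Tr}\Big(\Pi^*E\Pi\sum_cT_cET_c^*\Big)\le C4^kd^{3k}p^{1/2}\le Cp^{1/2+5\delta/6}.$$
Each exceptional $c$ contributes at least $1/4$ to this sum. So for large $p$ there are at most $p^{1/2+\delta}$ exceptional values.

### 5.3. Slow mixing forces $c$ to be exceptional

Let $\theta=1/(100L)$ and $\kappa=\theta^2$. Suppose a unit vector $\phi\in\ell^2_0$ satisfies $\|K^3\phi\|^2>1-\kappa\alpha$. Put $\phi_j=K^j\phi$. For $j=0,1,2$,
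$$\sum_s\mu(s)\|T_s\phi_j-P_\mu\phi_j\|^2=\|\phi_j\|^2-\|P_\mu\phi_j\|^2=\|\phi_j\|^2-\|\phi_{j+1}\|^2\le\kappa\alpha.$$
The terms $s=0$ and $s=1$ give

$$\|T_1\phi_j-\phi_j\|\le2\theta,\qquad\|\phi_{j+1}-\Pi T_c\phi_j\|\le\theta\qquad(j=0,1,2).\tag{12}$$

Since $U_1\Pi T_c=\Pi T_cT_1$, it follows that $\|U_1\phi_j-\phi_j\|\le4\theta$ for $j=1,2$. For these $j$, the operators $P,P^*$ move $\phi_j$ by at most $2L\theta$, and $Q,Q^*$ move it by at most $4L\theta$. Thus $\|M\phi_j-\phi_j\|\le12L\theta$. As $I-M\ge1/2$ on $\ell_0^2\cap\ker E$,
$$\|\phi_j-E\phi_j\|\le24L\theta\qquad(j=1,2).$$
Combining this with (12) and $\|\phi_2\|\ge1-\theta$ gives
$$\|E\Pi T_cE\phi_1\|\ge\|E\phi_2\|-25L\theta\ge\|\phi_2\|-49L\theta\ge1-50L\theta=\tfrac12.$$
Since $\|\phi_1\|\le1$, the value $c$ is exceptional.

Every non-exceptional $c$ therefore has $\|K^3\|_0^2\le1-\kappa\alpha$, and (2) gives the bound on the mixing time. This proves Theorem 2. ∎

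**Corollary 10.** With $d,\delta,p,a$ as in Theorem 2, for all but $p^{1/2+\delta}$ values of $c$, the 4-regular multigraph on $\mathbb F_p$ with edges $x\sim x+1$ and $x\sim ax^d+c$ has spectral gap bounded below by a positive constant depending only on $d$ and $\delta$.

*Proof.* Take $\mu$ uniform on $\{0,1\}$ and $c$ non-exceptional. For every unit vector $\phi\in\ell_0^2$,
$$\kappa/4\le\|K^3\phi-\phi\|\le3\|K\phi-\phi\|\le3\big(\|T_1\phi-\phi\|+\|\Pi T_c\phi-\phi\|\big).$$
This bounds the Dirichlet form of the graph from below. ∎
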